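\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\psaw}{\mathsf{W}}
\newcommand{\closes}{\text{ closes}}
\newcommand{\loops}{\mathrm{Loop}}

\title[Self-avoiding polygons and walks]{On self-avoiding polygons and walks: \\ the closing probability via entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a uniformly chosen $n$-step self-avoiding walk from the origin of $\Z^d$, where $d \geq 2$. We prove that the probability that $\Gamma$ ends next to the origin is at most $n^{-1+o(1)}$ for a set of odd $n$ of density one. Hammond obtained the bound $n^{-4/7+o(1)}$, for $d=2$ and on a set of positive upper density, by combining the snake method with polygon joining. We replace both techniques by one short computation, which bounds the entropy of a random polygon of random length.
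\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Self-avoiding walk is the lattice model of a polymer that goes back to Flory and Orr~\cite{Flory,Orr}; the book~\cite{MS93} presents its classical theory. Such a walk is expected to end far from where it began, but in low dimensions it has proved hard even to show that it rarely ends one step away. This article gives a short argument for a bound of that kind.

\subsection{The model}

Fix $d \geq 2$, and write $\N = \{0,1,2,\ldots\}$. A {\em self-avoiding walk} of length $n$ is a sequence $\gamma_0 = 0, \gamma_1,\ldots,\gamma_n$ of distinct points of $\Z^d$ in which consecutive points are nearest neighbours. We write $c_n$ for the number of these walks, $\psaw_n$ for the uniform law on them, and $\Gamma$ for a sample from this law.

A self-avoiding walk of length $n \geq 2$ {\em closes} if $\gamma_n$ is a neighbour of the origin, which can happen only when $n$ is odd. Its $n$ edges and the edge from $\gamma_n$ to $0$ then form a cycle. This set of $n+1$ edges, or any translate of it, is a {\em polygon} of length $n+1$. Our object of study is the {\em closing probability} $\psaw_n(\Gamma \closes)$.

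\subsection{Walk numbers, polygon numbers and their exponents}

Let $p_\ell$ count the translation classes of polygons of length $\ell$, so that $p_\ell > 0$ exactly when $\ell \geq 4$ is even. A closing walk of length $\ell - 1$ amounts to such a class, a starting vertex and a direction of travel. Hence
\begin{equation}\label{e.ratio}
 \psaw_n(\Gamma \closes) = \frac{2(n+1)\,p_{n+1}}{c_n} \qquad \text{for } n \geq 2 \, .
\end{equation}

The connective constant $\mu = \lim_n c_n^{1/n}$ exists in $(0,\infty)$, and
\begin{equation}\label{e.classical}
 c_n \geq \mu^n \qquad \text{and} \qquad p_n \leq (d-1)\,\mu^n \qquad \text{for } n \geq 1 \, .
\end{equation}
These are the textbook consequences of the submultiplicativity of $c_n$ and of the supermultiplicativity of $p_n/(d-1)$. See~\cite[(1.2.10), (3.2.5) and (3.2.9)]{MS93} and, for the origin of the polygon bound,~\cite{Hammersley}.

Following~\cite{HJoin}, we measure the slack in~(\ref{e.classical}) by exponents $\xi_n$, for $n \geq 2$, and $\theta_n$, for even $n \geq 4$:
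\begin{equation}\label{e.exponents}
 c_n = n^{\xi_n} \mu^n \qquad \text{and} \qquad p_n = n^{-\theta_n} \mu^n \, .
\end{equation}

\subsection{Earlier bounds on the closing probability}

Duminil-Copin, Glazman, Hammond and Manolescu~\cite{DGHM} bounded the closing probability by $n^{-1/4+o(1)}$ in every dimension $d \geq 2$. Hammond~\cite{HPattern} developed their argument into the {\em snake method} and improved the bound to $n^{-1/2+o(1)}$. Both results hold for all large odd $n$. For $d \geq 5$, the lace expansion of Hara and Slade~\cite{HS92} shows that $\sum_n n^a \, \psaw_n(\Gamma \closes)$ converges whenever $a < d/2 - 1$.

Other results hold only for a set of lengths, whose size is measured as follows.

\begin{definition}
Let $A \subseteq \N$ consist of integers of one parity. Its limit supremum density is $\limsup_N N^{-1} \vert A \cap [0,2N] \vert$. When the limit exists, it is called the limiting density of~$A$.
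\end{definition}

In the plane, Madras~\cite{Madras95} joined pairs of polygons to prove that $\liminf \theta_n \geq 1/2$. Hammond~\cite{HCount} refined the joining to show, for each $\delta > 0$, that $\theta_n \geq 3/2 - \delta$ on a set of limiting density one. By~(\ref{e.ratio}), this is a second route to the exponent $1/2$ for typical~$n$. He then passed that exponent by using the snake method and polygon joining together. The next statement is the main theorem of~\cite{HJoin}.

\begin{theorem}[Hammond]\label{t.hammond}
Let $d=2$.
\begin{enumerate}
\item For each $\eps > 0$, the odd $n$ with $\psaw_n(\Gamma \closes) \leq n^{-4/7+\eps}$ have limit supremum density at least $1/1250$.
\item If $\theta_n$ and $\xi_n$ converge to limits $\theta,\xi \in [0,\infty]$, then $\theta + \xi \geq 5/3$, and $\psaw_n(\Gamma \closes) \leq n^{-2/3+o(1)}$.
\end{enumerate}
\end{theorem}

We know of no proof of this theorem other than Hammond's, which also appears in~\cite{HAll}, and of no later improvement to it.

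\subsection{The main result}

We prove a stronger form of both assertions, in every dimension.

\begin{theorem}\label{t.main}
Let $d \geq 2$.
\begin{enumerate}
\item For each $a \in (0,1)$, the bound
$$
 \psaw_n(\Gamma \closes) \leq n^{-a}
$$
holds on a set of odd $n$ of limiting density one. In fact, it fails for only $O(N^a \log N)$ values of $n \leq N$.
\item If $\theta_n$ and $\xi_n$ converge to limits $\theta,\xi \in [0,\infty]$, then $\theta + \xi \geq 2$, and $\psaw_n(\Gamma \closes) \leq n^{-1+o(1)}$.
\end{enumerate}
\end{theorem}

Theorem~\ref{t.hammond} follows on taking $d=2$ and $a = 4/7$. The first part allows exceptional lengths, so it does not supersede the bound for all lengths in~\cite{HPattern}. Nor should it be sharp: the planar exponent is predicted to be $59/32$, as is explained in~\cite[Section~1]{HJoin}.

\subsection{Entropy in place of snakes and joining}

The theorem comes from an inequality that compares one walk number with all the later polygon numbers at once.

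\begin{proposition}\label{p.kraft}
For $d \geq 2$ and $n \geq 1$,
\begin{equation}\label{e.kraft}
 \sum_{\ell > n} 2\ell \, p_\ell \, c_n^{-\ell/n} \leq 1 \, .
\end{equation}
\end{proposition}

We have not seen this inequality before, but its ingredients are familiar. It is a variant of Kraft's inequality for prefix-free codes~\cite{Kraft}, with $c_n^{1/n}$ in place of the size of the alphabet. The replacement rests on Shannon's observation~\cite{Shannon} that, in a stationary sequence, the entropy of a letter given its predecessors is at most the entropy per letter of an initial block; see also~\cite[Chapter~4]{CT}. Counting by the chain rule for entropy is a standard technique. Radhakrishnan's proof of Br\'egman's theorem~\cite{Rad} is a well-known example, and~\cite{CDGHMM} adapts that proof to control how often a random cycle-factor of a regular graph closes a cycle.

Two features of our proof have counterparts in the snake method of~\cite{DGHM,HPattern}. One is the invariance of a uniform polygon under a shift of its starting point. The other is that a polygon returns to its starting point only once. This plays the role of the fact, used in~\cite[Section~3.2]{HPattern}, that one walk can close at most $2d$ initial segments of another.

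\medskip

\noindent{\bf Structure of the paper.}
Section~\ref{s.tools} sets up notation, and Section~\ref{s.ideas} describes the argument informally. Section~\ref{s.reduce} deduces Theorem~\ref{t.main} from Proposition~\ref{p.kraft}, which is proved in Section~\ref{s.kraft}. The only outside inputs are~(\ref{e.classical}) and the three basic properties of entropy listed in Section~\ref{s.entropy}.

\section{Some notation and tools}\label{s.tools}

Logarithms are natural. For a sequence $x = (x_1,x_2,\ldots)$, we write $x_{[i,j]} = (x_i,\ldots,x_j)$, which is the empty sequence if $j < i$.

\subsection{Loops}

We record a polygon, with a starting vertex and a direction, by listing its steps.

\begin{definition}
A loop of length $\ell \geq 4$ is a sequence $x = (x_1,\ldots,x_\ell)$ of unit vectors of $\Z^d$ whose partial sums $s_k = x_1 + \cdots + x_k$, $0 \leq k \leq \ell - 1$, are distinct, and for which $s_\ell = s_0 = 0$. The set of such loops is denoted by $\loops_\ell$.
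\end{definition}

Deleting the last step identifies $\loops_\ell$ with the set of closing walks of length $\ell - 1$. Thus $\vert \loops_\ell \vert = 2\ell \, p_\ell$.

\begin{lemma}\label{l.loops}
Let $x \in \loops_\ell$.
\begin{enumerate}
\item The length $\ell$ is the least $k \geq 1$ for which $x_1 + \cdots + x_k = 0$.
\item If $n < \ell$, then $x_{[1,n]}$ lists the steps of a self-avoiding walk of length $n$.
\item The rotation $x \mapsto (x_2,\ldots,x_\ell,x_1)$ is a bijection of $\loops_\ell$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.}
The first two statements are immediate from the definition. The rotated sequence has sum zero, and its partial sums of orders $0,\ldots,\ell-1$ are the distinct points $s_1 - s_1, \ldots, s_\ell - s_1$. It is therefore a loop. Rotation is bijective because its $\ell$-th power is the identity. \qed

\subsection{Entropy}\label{s.entropy}

For random variables $U$ and $V$ with finitely many values, set
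$$
 H(U) = - \sum_u \PP(U=u) \log \PP(U=u) \, , \qquad H(U \mid V) = \sum_v \PP(V=v) \, H(U \mid V=v) \, .
$$
The sums run over values of positive probability, and $H(U \mid V=v)$ is the entropy of $U$ under $\PP(\, \cdot \mid V=v)$. We use these facts from~\cite[Chapter~2]{CT}.
\begin{itemize}
\item[(H1)] If $U$ takes at most $r$ values, then $H(U) \leq \log r$.
\item[(H2)] The chain rule: $H(U_1,\ldots,U_k) = \sum_{i=1}^k H\big(U_i \mid U_{[1,i-1]}\big)$.
\item[(H3)] Conditioning does not increase entropy: $H(U \mid V,V') \leq H(U \mid V)$.
\end{itemize}
Finally, we abbreviate the entropy per step of the uniform walk, and its closing probability, by
$$
 h_n = \tfrac{1}{n} \log c_n \qquad \text{and} \qquad w_n = \psaw_n(\Gamma \closes) \, .
$$
By~(\ref{e.classical}) and $c_n \leq (2d)^n$, we have $\log \mu \leq h_n \leq \log (2d)$.

\section{An outline of the ideas}\label{s.ideas}

This section is motivation only, and the proofs do not rely on it.

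Choose a random length $L > n$, choose a uniform loop of that length, and reveal its steps one by one. Rotation makes any $n$ consecutive steps look like the first $n$, which form a self-avoiding walk. So the loop reveals information at a rate of at most $h_n$ per step. The steps also determine $L$, since the loop stops when it first returns to the origin. The same budget of $h_n$ per step must therefore pay for the choice of the length as well as for the choice of the loop. It cannot do so if polygons are plentiful at too many lengths, and this is what~(\ref{e.kraft}) expresses.

To see the consequence for closing, note that the term of~(\ref{e.kraft}) with $\ell = m+1$ is comparable to $w_m$ when $h_m$ is within $O(1/m)$ of $h_n$. Consider lengths $m$ of order $N$. Unless $w_m$ is already $O(1/N)$, the value $h_m$ lies within $O(N^{-1}\log N)$ of $\log \mu$. The lengths that matter thus fall into $O(\log N)$ classes, in each of which $h_m$ varies by $O(1/N)$. The closing probabilities in a class have a bounded sum, so their average over all lengths of order $N$ is $O(N^{-1}\log N)$.

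\section{Proving Theorem~\ref{t.main}}\label{s.reduce}

In this section we assume Proposition~\ref{p.kraft}. Both parts of the theorem will be read off from the following estimate.

\begin{proposition}\label{p.sum}
There is a constant $C = C(d)$ such that, for every integer $N \geq 2$,
$$
 \sum_{N \leq m < 2N} \psaw_m(\Gamma \closes) \leq C \log N \, .
$$
\end{proposition}

\noindent{\bf Proof of Theorem~\ref{t.main}(2).}
By~(\ref{e.ratio}) and~(\ref{e.exponents}), for odd $n \geq 3$,
$$
 w_n = 2\mu \, (n+1)^{1-\theta_{n+1}} \, n^{-\xi_n} \, .
$$
If $\theta + \xi = \infty$, this decays faster than any power of $n$, and both claims hold. Otherwise, $w_n = n^{1-\theta-\xi+o(1)}$ for odd $n$. The sum in Proposition~\ref{p.sum} is then $N^{2-\theta-\xi+o(1)}$. Hence $\theta + \xi \geq 2$, and $w_n \leq n^{-1+o(1)}$. \qed

\medskip

\noindent{\bf Proof of Theorem~\ref{t.main}(1).}
Call $n \geq 2$ exceptional if $w_n > n^{-a}$. For $i \geq 1$, each exceptional $n \in [2^i,2^{i+1})$ has $w_n > 2^{-(i+1)a}$. By Proposition~\ref{p.sum}, there are at most $C \, 2^{(i+1)a} \log (2^i)$ of them. Summing over those $i$ with $2^i \leq N$, we find that at most
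$$
 C \, (1-2^{-a})^{-1} (2N)^a \log N
$$
values $n \leq N$ are exceptional. This is $o(N)$, because $a < 1$. \qed

\medskip

\noindent{\bf Proof of Proposition~\ref{p.sum}.}
By~(\ref{e.ratio}), we have $2(m+1)p_{m+1} = w_m e^{m h_m}$. Put $\ell = m+1$ in~(\ref{e.kraft}) and multiply by $e^{h_n}$ to obtain, for every $n \geq 2$,
\begin{equation}\label{e.weighted}
 \sum_{m \geq n} w_m \, e^{m(h_m - h_n)} \leq e^{h_n} \leq 2d \, .
\end{equation}
Since $h_m \geq \log \mu$, the integers in $[N,2N)$ are partitioned by the classes
$$
 I_j = \Big\{ m \in \N \cap [N,2N) : \ \tfrac{j}{2N} \leq h_m - \log \mu < \tfrac{j+1}{2N} \Big\} \, , \qquad j \in \N \, .
$$
If $I_j$ is non-empty, apply~(\ref{e.weighted}) with $n = \min I_j$. Each $m \in I_j$ satisfies $m \geq n$ and $m(h_m - h_n) \geq -m/(2N) \geq -1$. Therefore
\begin{equation}\label{e.class}
 \sum_{m \in I_j} w_m \leq 2de \, .
\end{equation}
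We use this bound for $j < J$, where $J = \lceil 4 \log N \rceil$. If instead $m \in I_j$ with $j \geq J$, then $c_m \mu^{-m} \geq e^{mJ/(2N)} \geq N^2$. In this case,~(\ref{e.ratio}) and~(\ref{e.classical}) give
$$
 w_m \leq \frac{2(m+1)(d-1)\mu^{m+1}}{N^2 \mu^m} \leq \frac{4(d-1)\mu}{N} \, .
$$
There are at most $N$ such values of $m$. Together with~(\ref{e.class}), this yields
$$
 \sum_{N \leq m < 2N} w_m \leq 2de \, \lceil 4 \log N \rceil + 4(d-1)\mu \, ,
$$
which proves the proposition. \qed

\section{Deriving Proposition~\ref{p.kraft}}\label{s.kraft}

Fix $n \geq 1$ and an even integer $M \geq 4$ with $M > n$. It suffices to show, for every such $M$, that the positive number
$$
 Z = \sum_{\ell = n+1}^{M} 2\ell \, p_\ell \, e^{-h_n \ell}
$$
is at most one. Let $X$ be a random loop whose law $\PP$ gives mass $Z^{-1} e^{-h_n \ell}$ to each loop of each length $\ell \in \{n+1,\ldots,M\}$. Write $L$ for the length of $X$. Directly from the definition of entropy,
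\begin{equation}\label{e.exact}
 H(X) = h_n \, \E L + \log Z \, .
\end{equation}
Our task is thus to prove that $H(X) \leq h_n \, \E L$.

Denote the steps of $X$ by $X_1,\ldots,X_L$, and set $X_t$ equal to a blank symbol $*$ for $L < t \leq M$. The loop $X$ and the sequence $X_{[1,M]}$ determine each other, so they have the same entropy.

\begin{lemma}\label{l.step}
For $n < t \leq M$,
$$
 H\big( X_t \mid X_{[1,t-1]} \big) \leq h_n \, \PP(L \geq t) \, .
$$
\end{lemma}

\noindent{\bf Proof.}
The event $\{L \geq t\}$ has positive probability, since $p_M > 0$. Write $\PP_t = \PP(\, \cdot \mid L \geq t)$, and let $H_t$ denote entropy under $\PP_t$.

By Lemma~\ref{l.loops}(1), the sequence $X_{[1,t-1]}$ determines whether $L \geq t$. A value of this sequence for which $L < t$ forces $X_t = *$, and so contributes nothing to $H(X_t \mid X_{[1,t-1]})$. For any other value $v$, we have $\PP(X_{[1,t-1]} = v) = \PP(L \geq t) \, \PP_t(X_{[1,t-1]} = v)$, and the conditional law of $X_t$ given $X_{[1,t-1]} = v$ is the same under $\PP$ and $\PP_t$. Hence
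\begin{equation}\label{e.stop}
 H\big( X_t \mid X_{[1,t-1]} \big) = \PP(L \geq t) \, H_t\big( X_t \mid X_{[1,t-1]} \big) \, .
\end{equation}

The law $\PP_t$ is a mixture of the uniform laws on the sets $\loops_\ell$ with $\ell \geq t$. By Lemma~\ref{l.loops}(3), it is invariant under rotation of the loop. Let $1 \leq k \leq n$. Rotating $t-k$ times, we see that $X_{[t-k+1,t]}$ and $X_{[1,k]}$ have the same law under $\PP_t$. By (H3), then,
$$
 H_t\big( X_t \mid X_{[1,t-1]} \big) \leq H_t\big( X_t \mid X_{[t-k+1,t-1]} \big) = H_t\big( X_k \mid X_{[1,k-1]} \big) \, .
$$
Averaging over $k \in \{1,\ldots,n\}$ and applying (H2), we obtain
$$
 H_t\big( X_t \mid X_{[1,t-1]} \big) \leq \tfrac{1}{n} H_t\big( X_{[1,n]} \big) \leq \tfrac{1}{n} \log c_n = h_n \, .
$$
The second inequality is (H1): by Lemma~\ref{l.loops}(2), the sequence $X_{[1,n]}$ takes at most $c_n$ values. Substitution in~(\ref{e.stop}) completes the proof. \qed

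\medskip

\noindent{\bf Proof of Proposition~\ref{p.kraft}.}
Lemma~\ref{l.loops}(2) and (H1) also give $H(X_{[1,n]}) \leq \log c_n = n h_n$. By the chain rule and Lemma~\ref{l.step},
\begin{align*}
 H(X) &= H\big( X_{[1,n]} \big) + \sum_{t=n+1}^{M} H\big( X_t \mid X_{[1,t-1]} \big) \\
 &\leq h_n \Big( n + \sum_{t=n+1}^{M} \PP(L \geq t) \Big) = h_n \, \E L \, ,
\end{align*}
where the last equality holds because $n < L \leq M$. Comparison with~(\ref{e.exact}) shows that $Z \leq 1$. Letting $M \to \infty$, we obtain~(\ref{e.kraft}). \qed

\begin{thebibliography}{99}

\bibitem{CDGHMM}
M.~Christoph, N.~Dragani\'c, A.~Gir\~ao, E.~Hurley, L.~Michel and A.~M\"uyesser.
Cycle-factors of regular graphs via entropy.
arXiv:2507.19417, 2025.

\bibitem{CT}
T.~M. Cover and J.~A. Thomas.
{\em Elements of Information Theory}.
Second edition, Wiley, 2006.

\bibitem{DGHM}
H.~Duminil-Copin, A.~Glazman, A.~Hammond and I.~Manolescu.
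On the probability that self-avoiding walk ends at a given point.
{\em Ann. Probab.}, 44:955--983, 2016.

\bibitem{Flory}
P.~J. Flory.
{\em Principles of Polymer Chemistry}.
Cornell University Press, 1953.

\bibitem{Hammersley}
J.~M. Hammersley.
The number of polygons on a lattice.
{\em Proc. Cambridge Philos. Soc.}, 57:516--523, 1961.

\bibitem{HAll}
A.~Hammond.
On self-avoiding polygons and walks: counting, joining and closing.
arXiv:1504.05286, 2015.

\bibitem{HCount}
A.~Hammond.
An upper bound on the number of self-avoiding polygons via joining.
{\em Ann. Probab.}, 46:175--206, 2018.

\bibitem{HPattern}
A.~Hammond.
On self-avoiding polygons and walks: the snake method via pattern fluctuation.
{\em Trans. Amer. Math. Soc.}, 372:2335--2356, 2019. arXiv:1808.09597.

\bibitem{HJoin}
A.~Hammond.
On self-avoiding polygons and walks: the snake method via polygon joining.
{\em Electron. J. Probab.}, 24, no.~49:1--43, 2019. arXiv:1808.10500.

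\bibitem{HS92}
T.~Hara and G.~Slade.
Self-avoiding walk in five or more dimensions. I. The critical behaviour.
{\em Comm. Math. Phys.}, 147:101--136, 1992.

\bibitem{Kraft}
L.~G. Kraft.
{\em A device for quantizing, grouping, and coding amplitude modulated pulses}.
Master's thesis, MIT, 1949.

\bibitem{Madras95}
N.~Madras.
A rigorous bound on the critical exponent for the number of lattice trees, animals, and polygons.
{\em J. Stat. Phys.}, 78:681--699, 1995.

\bibitem{MS93}
N.~Madras and G.~Slade.
{\em The Self-Avoiding Walk}.
Birkh\"auser, 1993.

\bibitem{Orr}
W.~J.~C. Orr.
Statistical treatment of polymer solutions at infinite dilution.
{\em Trans. Faraday Soc.}, 43:12--27, 1947.

\bibitem{Rad}
J.~Radhakrishnan.
An entropy proof of Bregman's theorem.
{\em J. Combin. Theory Ser. A}, 77:161--164, 1997.

\bibitem{Shannon}
C.~E. Shannon.
A mathematical theory of communication.
{\em Bell System Tech. J.}, 27:379--423 and 623--656, 1948.

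\end{thebibliography}

\end{document}
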